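# Zariski's residual finiteness question for plane curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zariski asked whether the fundamental group of the complement of a plane algebraic curve is always residually finite. We show that it is not, by an explicit irreducible curve of degree 28. We then construct an irreducible curve whose complement has infinite fundamental group but only cyclic finite coverings. Finally, we show that every quasi-projective group embeds in the quotient of a plane curve group by its centre.

## 1. Introduction

All varieties are complex. For a reduced curve $C\subset\mathbb P^2$ put $\pi_C=\pi_1(\mathbb P^2\setminus C)$. Zariski asked whether $\pi_C$ is always residually finite ([Za, Ch. VIII]; see also [Lib, §2.2] and [YZ, Question 1.1]). Equivalently: do the finite coverings of the plane branched along $C$ detect every nontrivial loop in the complement?

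### Previous results

- Toledo [To] found smooth projective varieties whose fundamental groups are not residually finite. Hu and Wu [HW] recently found projective surfaces whose fundamental groups are infinite with trivial profinite completion. These results do not give plane curve complements.
- For Hurwitz curves, the symplectic analogues of plane curves, the answer is negative (Kulikova [Kva]). Suciu [Su] realized her example in degree 12 and showed that it is not algebraic. His paper, of November 2026, records Zariski's question as open.
- The answer is positive in degree at most 5 (Ye and Zhu [YZ]).

### New results

Let $\widetilde\Sigma$ be the preimage of $\mathrm{Sp}_4(\mathbb Z)$ in the universal covering group of $\mathrm{Sp}_4(\mathbb R)$. Let $\operatorname{Disc}$ be the discriminant of a sextic in $x$.

**Theorem 1.** *The expression*
$$h=z^{-12}\operatorname{Disc}\bigl(u^4x^3+z^3(w_0+w_1x+\dots+w_6x^6)\bigr)$$
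*is an irreducible form of degree 28 in $u,z,w_0,\dots,w_6$. Substitute general linear forms in three variables for these nine variables, and let $C$ be the resulting irreducible plane curve. Then $[\pi_C,\pi_C]\cong[\widetilde\Sigma,\widetilde\Sigma]$, and $\pi_C$ is not residually finite.*

Residual finiteness can in fact fail as badly as possible.

**Theorem 2.** *There is an irreducible plane curve $C$ such that $\pi_C$ is infinite and its profinite completion is $\mathbb Z/\deg C$.*

Thus $\pi_C$ has the same finite quotients as the group of a smooth curve of the same degree. By Malcev's theorem it also has the same finite-dimensional linear representations. In particular, these invariants cannot decide whether a plane curve group is abelian.

Call a group *(quasi-)projective* if it is the fundamental group of a smooth connected (quasi-)projective variety. Let $K_d(G)$ be the kernel of the product map $G^d\to G^{\rm ab}$.

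**Theorem 3.** *Every quasi-projective group $G$ embeds in $\pi_C/Z(\pi_C)$ for some plane curve $C$. If $G$ is projective, then $C$ can be chosen irreducible, with $\pi_C$ a central extension of $K_d(G)\rtimes S_d$ and $d$ as large as we wish.*

All three theorems rest on one construction. An *arc* in a smooth quasi-projective variety $M$ is a holomorphic map from a punctured disc to $M$ that extends holomorphically over $0$ as a map to a projective closure of $M$. A small circle around $0$ determines a conjugacy class in $\pi_1(M)$, called an *arc class*. Meridians of divisors and their positive powers are examples. A *filling* is a surjection $\pi_1(M)\to Q$ whose kernel is normally generated by finitely many arc classes.

**Theorem 4.** *Let $V\subset\mathbb P^n$, $n\ge2$, be a hypersurface with $r$ irreducible components, and let $\pi_1(\mathbb P^n\setminus V)\to Q$ be a filling. Then there are a plane curve $C$ with $r$ components and a surjection $\pi_C\to Q$ with finitely generated central kernel.*

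*In particular, the fundamental group of every smooth rational quasi-projective variety is a quotient of some $\pi_C$ by a finitely generated central subgroup.*

### Sources of the ideas

In his classification of the Alexander modules of irreducible Hurwitz curves, Kulikov [Ku, §3.1] makes a power of a meridian central by adding relations to a presentation. We show that this operation can be carried out algebraically, and for any arc class. Birational transformations were used earlier to produce cyclic central extensions of a given curve group, by Uludağ [Ul] and Garber [Ga].

Theorem 2 uses Toledo's normal bundle argument [To] and the idea of Hu and Wu [HW] of giving the mirror of a reflection an odd orbifold weight. They remove the last finite quotient by passing to a finite covering, which is not available to us. We use instead two crossing families of mirrors on the moduli space of K3 surfaces of degree 10.

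The groups $K_d(G)$ appear in Liedtke's work on Galois closures of generic projections [Lie].

### Standard facts

**(F1)** Let $Z$ be a proper closed analytic subset of a connected complex manifold $M$. Then $\pi_1(M\setminus Z)\to\pi_1(M)$ is onto. Its kernel is normally generated by one meridian for each codimension-one component of $Z$. The same holds for orbifolds, with meridians taken in the charts.

**(F2)** (Zariski; see [HL].) Let $V\subset\mathbb P^n$ be a hypersurface and $P$ a general linear subspace. Then $\pi_1(P\setminus V)\to\pi_1(\mathbb P^n\setminus V)$ is onto if $P$ is a line and bijective if $P$ is a plane. In the latter case $P\cap V$ has the same degree and number of components as $V$, by Bertini's theorem.

**(F3)** ([No, Lemma 1.5].) Let $M\to B$ be a dominant morphism of smooth connected varieties with connected general fibre $F$. Suppose that, outside a subset of codimension at least two in $B$, every fibre has a point where the morphism is smooth. Then $\pi_1(F)\to\pi_1(M)\to\pi_1(B)\to1$ is exact.

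**(F4)** (Deligne [De].) Let $\zeta$ generate the infinite cyclic kernel of $\widetilde\Sigma\to\mathrm{Sp}_4(\mathbb Z)$. Every homomorphism from $\widetilde\Sigma$ to a finite group kills $\zeta^2$.

## 2. Making a loop central

A *cone complement with $r$ components* is a variety $U=\{f_1\cdots f_r\ne0\}\subset\mathbb C^n$, where the $f_i$ are pairwise non-proportional irreducible forms. Linking numbers identify $H_1(U)$ with $\mathbb Z^r$.

The *scalar loop* $\delta\in\pi_1(U)$ is the class of $\theta\mapsto e^{i\theta}x$. It is central, and $\pi_1(U)/\langle\delta\rangle$ is the fundamental group of the corresponding projective complement.

We write $G/[G,\gamma]$ for the largest quotient of a group $G$ in which $\gamma$ is central.

**Proposition 2.1.** *Let $U$ be a cone complement with $r$ components, let $G=\pi_1(U)$, and let $\gamma\in G$ represent an arc class. There are a cone complement $Y$ with $r$ components and a morphism $U\to Y$ inducing an isomorphism*
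$$G/[G,\gamma]\cong\pi_1(Y).$$
*The scalar loop of $Y$ lies in the subgroup generated by the images of $\gamma$ and $\delta$.*

*Proof.* Let $\alpha(z)$ be the arc. Multiplying it by a power of $z$ multiplies $\gamma$ by a power of $\delta$. So we may assume that $\alpha$ is holomorphic at $0$ as a map to $\mathbb C^n$.

Put $a_i=\operatorname{ord}_0f_i(\alpha(z))$ and choose $k>\max a_i$. Let $p$ be the Taylor polynomial of $\alpha$ modulo $z^k$. For $(u,z,w)\in\mathbb C^2\times\mathbb C^n$ set
$$\psi(u,z,w)=u^{k+1}p(z/u)+z^kw.$$
This polynomial map is homogeneous of degree $k+1$. Since $k>a_i$, we have
$$f_i\circ\psi=z^{a_i}h_i,$$
where $h_i$ is a form whose restriction to $z=0$ is a nonzero constant times a power of $u$.

The map $\Psi=(u,z,\psi)$ is an automorphism of $\mathbb C\times\mathbb C^*\times\mathbb C^n$, and $z\nmid h_i$. Hence the $h_i$ are irreducible and pairwise non-proportional. Put $Y=\{h_1\cdots h_r\neq0\}$. Then
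$$\Psi:\ Y\setminus\{z=0\}\ \xrightarrow{\ \sim\ }\ \mathbb C\times\mathbb C^*\times U.$$
The fundamental group of the right side is $\langle c\rangle\times G$, where $c$ generates $\pi_1(\mathbb C^*)$.

The divisor $Y\cap\{z=0\}$ is nonempty and irreducible. The disc
$$z\longmapsto\bigl(1,\ z,\ (\alpha(z)-p(z))/z^k\bigr)$$
meets it transversally, and $\Psi$ carries this disc to $z\mapsto(1,z,\alpha(z))$. The meridian of the divisor is therefore $c\gamma$. By (F1),
$$\pi_1(Y)=(\langle c\rangle\times G)/\langle\!\langle c\gamma\rangle\!\rangle=G/[G,\gamma].$$
The required morphism is $x\mapsto\Psi^{-1}(1,1,x)$. The scalar loop of $Y$ is $c\delta^{k+1}=\gamma^{-1}\delta^{k+1}$. ∎

*Proof of Theorem 4.* Let $U$ be the cone complement over $\mathbb P^n\setminus V$. Lifting the arcs to $U$, write
$$Q=\pi_1(U)/\langle\!\langle\delta,\gamma_1,\dots,\gamma_s\rangle\!\rangle$$
with each $\gamma_i$ an arc class. Morphisms take arcs to arcs, so we may apply Proposition 2.1 successively to $\gamma_1,\dots,\gamma_s$.

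We obtain a cone complement $Y$ with $r$ components such that $A=\langle\delta,\gamma_1,\dots,\gamma_s\rangle$ is central in $\pi_1(Y)$ and $\pi_1(Y)/A=Q$. The scalar loop of $Y$ lies in $A$. Now projectivize and apply (F2).

For the last assertion, let $X$ be smooth and rational. After multiplying by an affine space we may assume $\dim X\ge2$. Some dense open $X'\subset X$ is isomorphic to the complement of a projective hypersurface, and $\pi_1(X')\to\pi_1(X)$ is a filling by (F1). ∎

## 3. Proof of Theorem 1

Let $U\subset\mathbb C^7$ be the space of binary sextics $F$ with nonzero discriminant, and let $G=\pi_1(U)$. The discriminant is irreducible of degree 10.

**The group $G$.** Associate to $F$ the genus two curve $y^2=F(x)$, together with the basis $(dx/y,\ x\,dx/y)$ of its holomorphic differentials. Conversely, a genus two curve with a basis $(\omega_0,\omega_1)$ determines $x=\omega_1/\omega_0$ and $y=dx/\omega_0$, hence $F$. Thus $U$ is the quotient of the frame bundle of the Hodge bundle over Teichmüller space by the free action of the mapping class group $\mathrm{Mod}_2$.

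The analogous frame bundle over Siegel space retracts equivariantly onto the space of unitary frames, which is a copy of $\mathrm{Sp}_4(\mathbb R)$. Its quotient by $\mathrm{Sp}_4(\mathbb Z)$ therefore has fundamental group $\widetilde\Sigma$. The period map gives a morphism of central extensions
$$\begin{array}{ccccccccc}
1&\to&\pi_1(\mathrm{GL}_2\mathbb C)&\to&G&\to&\mathrm{Mod}_2&\to&1\\
&&\|&&\downarrow&&\downarrow\\
1&\to&\pi_1(\mathrm{GL}_2\mathbb C)&\to&\widetilde\Sigma&\to&\mathrm{Sp}_4(\mathbb Z)&\to&1.
\end{array}$$
So $G\to\widetilde\Sigma$ is onto, and its kernel maps isomorphically to the Torelli group. In genus two the Torelli group is normally generated by a separating Dehn twist $T$ [Po]. Let $\tau$ be the lift of $T$ to this kernel. Then
$$\widetilde\Sigma=G/\langle\!\langle\tau\rangle\!\rangle.$$

**The hypersurface.** Put $F=u^4x^3+z^3\sum w_ix^i$. Fix $u$ and $w$ with $uw_0w_6\ne0$, and let $z\to0$. Three roots of $F$ have the form $x=\lambda z+O(z^2)$, where $\lambda$ runs over the cube roots of $-w_0/u^4$. The other three have the same form in the coordinate $1/x$, with $w_6$ in place of $w_0$.

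Each triple contributes $z^6$ to the discriminant, which therefore vanishes to order exactly 12. So $h$ is a form of degree $40-12=28$, and $h\ne0$ where $z=0$ and $uw_0w_6\ne0$.

The map $(u,z,w)\mapsto(u,z,F)$ is an automorphism of $\mathbb C\times\mathbb C^*\times\mathbb C^7$. Exactly as in Proposition 2.1, it follows that $h$ is irreducible and that
$$\overline G:=\pi_1(\{h\ne0\})=G/[G,\gamma],$$
where $\gamma$ is the class of the arc $F_z=x^3+z^3(1+x^6)$.

Along $\gamma$, the three small roots make one full turn and the three large roots make one full turn in the opposite direction. This is the square of a Dehn twist about the circle $|x|=1$.

The mapping class group of the six-pointed sphere is $\mathrm{Mod}_2$ modulo the hyperelliptic involution [FM, §9.4]. Under this identification a separating twist maps to the square of the twist about $|x|=1$. The hyperelliptic involution is the image of the central element $\delta$. Hence $\gamma$ is conjugate to $\tau^{\pm1}$ times a central element of $G$. Therefore $\overline G=G/[G,\tau]$, which is a central extension of $\widetilde\Sigma$ by $\langle\tau\rangle$.

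**Conclusion.** The abelianization of $\mathrm{Sp}_4(\mathbb Z)$ is finite. By (F4), so is that of $\widetilde\Sigma$. Thus $\tau$ has nonzero image in $\overline G^{\rm ab}=\mathbb Z$, and $\langle\tau\rangle$ meets $[\overline G,\overline G]$ trivially.

The subgroup generated by the scalar loop of $\{h\ne0\}$ also meets $[\overline G,\overline G]$ trivially, since that loop has linking number 28. By (F2),
$$[\pi_C,\pi_C]\cong[\overline G,\overline G]\cong[\widetilde\Sigma,\widetilde\Sigma].$$
The last group has finite index in $\widetilde\Sigma$, so by (F4) it is not residually finite. ∎

## 4. Proof of Theorem 2

We construct a nontrivial group $\Lambda$ with no nontrivial finite quotient. We then show that it is a filling of the complement of an irreducible hypersurface.

### 4.1. Two families of mirrors

Let
$$L=\mathbf U_1\oplus\mathbf U_2\oplus E_8(-1)^2\oplus\mathbb Z\ell,\qquad \ell^2=-10,$$
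where $\mathbf U_1$ and $\mathbf U_2$ are hyperbolic planes with standard bases $e,f$ and $e',f'$. Let $D$ be one component of
$$\{[\omega]\in\mathbb P(L_{\mathbb C}):(\omega,\omega)=0,\ (\omega,\bar\omega)>0\}.$$
It is a symmetric space of noncompact type. Let $\Gamma\subset O(L)$ consist of the elements that preserve $D$ and act trivially on $L^*/L$. This group acts effectively on $D$. The quotient $\mathcal F=\Gamma\backslash D$ is the quasi-projective moduli space of quasi-polarized K3 surfaces of degree 10 [Hu, Ch. 6].

For $a\in L$ with $a^2<0$, let $r_a$ be the reflection in $a$. Its fixed set in $D$ is $D_a=\{(\omega,a)=0\}$. A *root* is a vector of square $-2$. Reflections in roots belong to $\Gamma$.

Put
$$v=\ell+5e,\qquad w=\ell+2e+2f.$$
Then $v^2=-10$, $w^2=-2$ and $(v,w)=0$, and both $v/5$ and $w/2$ lie in $L^*$. The reflection $r_v$ preserves $L$ and sends $\ell/10$ to $-\ell/10-e$. Consequently
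$$\sigma_v=-r_v,\qquad\sigma_w=r_w$$
belong to $\Gamma$. From now on, *mirrors* are the $\Gamma$-translates of $D_v$ and $D_w$. They form a locally finite family, with union $\mathcal H$.

**Lemma 4.1.** *Distinct mirrors in the same orbit are disjoint. If $D_{gv}$ meets $D_{g'w}$, then $(gv,g'w)=0$.*

*Proof.* If distinct $D_a$ and $D_b$ meet, then $a$ and $b$ span a negative definite plane, so $(a,b)^2<a^2b^2$.

For $g\in\Gamma$ we have $gv-v\in5L$. As $L$ is even, $(gv-v)^2\in50\mathbb Z$. Thus $(gv,v)\equiv-10\pmod{25}$, and $|(gv,v)|\ge10$.

Likewise $gw-w\in2L$ gives $(gw,w)\equiv2\pmod4$, so $|(gw,w)|\ge2$.

Finally, $(gv,g'w)$ is divisible by 10, and its square is less than 20 if the mirrors meet. ∎

**Lemma 4.2.** *The elements $\sigma_v$ and $\sigma_w$ normally generate $\Gamma$.*

*Proof.* Let $\Gamma_0$ be their normal closure and put $L_1=\mathbf U_2^\perp$. For $a\in L_1$ consider the Eichler transvection
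$$t(e',a):x\longmapsto x-(a,x)e'+(e',x)a-\tfrac12a^2(e',x)e'.$$
The lattice $L$ is even, and it contains two orthogonal hyperbolic planes and a unimodular sublattice of rank 20. By [GHS, Proposition 3.4], $\Gamma\cap SO(L)$ is therefore generated by the $t(e',a)$ and $t(f',a)$ with $a\in L_1$. These two families are conjugate under $r_{e'-f'}$, and $\det\sigma_w=-1$. So it suffices to show that
$$A=\{a\in L_1:t(e',a)\in\Gamma_0\}$$
is all of $L_1$.

The map $a\mapsto t(e',a)$ is an $O(L_1)$-equivariant homomorphism. Hence $A$ is a subgroup, invariant under reflections in roots of $L_1$. Taking commutators of $t(e',f)$ with $\sigma_v$ and $\sigma_w$, we see that $A$ contains
$$r_vf-f=v\qquad\text{and}\qquad r_wf-f=2w.$$

Let $\rho$ be a root of $E_8(-1)^2$. Then $\alpha=f+\rho$ is a root, and $A$ contains $r_\alpha v-v=5\alpha$ and $r_\alpha(2w)-2w=4\alpha$. Thus $f+\rho\in A$.

Every root of $E_8$ is a difference of two roots, so $A$ contains $E_8(-1)^2$ and then $f$. It also contains $e=r_{e-f}f$ and $\ell=v-5e$. ∎

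Let $\Pi$ be the orbifold fundamental group of $\Gamma\backslash(D\setminus\mathcal H)$. It fits into an exact sequence
$$1\to\pi_1(D\setminus\mathcal H)\to\Pi\to\Gamma\to1.$$
Take a small ball $B$ centred at a point of $D_v\cap D_w$. The group $\pi_1\bigl((B\setminus\mathcal H)/\langle\sigma_v,\sigma_w\rangle\bigr)$ is $\mathbb Z^2$. Its two meridians give commuting elements $m_v,m_w\in\Pi$. They map to $\sigma_v,\sigma_w$, and their squares are meridians of $D_v,D_w$ in $D$.

Since $D$ is contractible, (F1) and Lemma 4.2 give
$$\Pi/\langle\!\langle m_v,m_w\rangle\!\rangle=\Gamma/\langle\!\langle\sigma_v,\sigma_w\rangle\!\rangle=1.\tag{1}$$
Define
$$\Lambda=\Pi/\langle\!\langle m_v^{97},\,m_w^{101}\rangle\!\rangle.$$

### 4.2. Finite quotients

**Lemma 4.3.** *Every finite quotient of $\Lambda$ is trivial.*

*Proof.* The vector $b=3e+2f+\ell$ has square 2 and is orthogonal to $v$ and $w$. Choose roots $\rho_1,\rho_2$ in the first copy of $E_8(-1)$ with $(\rho_1,\rho_2)=1$, and a root $\rho_3$ in the second copy. Then $b+\rho_1$ and $\rho_2$ span a hyperbolic plane $\mathbf U_3$. The lattice
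$$N=\mathbf U_2\oplus\mathbf U_3\oplus\mathbb Z\rho_3$$
is orthogonal to $v$ and $w$.

Identify $N$ with the orthogonal complement of the symplectic form in $\bigwedge^2\mathbb Z^4$. Let $\mathrm{Sp}_4(\mathbb R)$ act on $N_{\mathbb R}$ accordingly, and trivially on $N^\perp$. The group $\mathrm{Sp}_4(\mathbb Z)$ acts trivially on $N^*/N=\mathbb Z/2$. Hence $gx-x\in N$ for $g\in\mathrm{Sp}_4(\mathbb Z)$ and $x\in L^*$. It follows that $\mathrm{Sp}_4(\mathbb Z)$ maps into $\Gamma$.

The maximal compact subgroup $\mathrm U(2)$ fixes a point $p_0=[\omega_0]\in D$ with $\omega_0\in N_{\mathbb C}$. It acts on $\omega_0$ by a character $\chi=\det^{\pm1}$. Normalize $(\omega_0,\bar\omega_0)=6$ and put
$$p(\epsilon)=[\,\omega_0+\epsilon(v+w)+\epsilon^2\bar\omega_0\,],\qquad|\epsilon|<1.$$
This is a holomorphic disc in $D$. It meets $D_v$ and $D_w$ only at $\epsilon=0$, and does so transversally. For $k\in\mathrm U(2)$ we have
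$$k\,p(\epsilon)=p(\chi(k)^{-1}\epsilon).\tag{2}$$

For $g\in\mathrm{Sp}_4(\mathbb R)$, the point $gp_0$ lies on $D_v\cap D_w$, and hence on no other mirror by Lemma 4.1. Its distance from the union of the other mirrors is a positive continuous function of $g$, invariant under left translation by $\mathrm{Sp}_4(\mathbb Z)$.

Choose $\epsilon(g)>0$ so that the distance from $p_0$ to $p(\epsilon(g))$ is half that distance. Then $g\mapsto g\,p(\epsilon(g))$ is an $\mathrm{Sp}_4(\mathbb Z)$-equivariant map
$$\mathrm{Sp}_4(\mathbb R)\longrightarrow D\setminus\mathcal H.$$
It induces a homomorphism $\widetilde\Sigma\to\Pi$. By (2), this homomorphism sends $\zeta$ to a conjugate of $(m_v^2m_w^2)^{\pm1}$.

By (F4), $m_v^4m_w^4=1$ in every finite quotient of $\Lambda$. Since 97 and 101 are distinct odd primes, this forces $m_v=m_w=1$ in the quotient. Now apply (1). ∎

### 4.3. Nontriviality

We use two results on nonpositive curvature.

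**(C1)** ([Al, Theorem 2.1].) Let $X$ be a complete CAT(0) space and $Z\subset X$ a closed convex subset. Let $X'\to X$ be a map of length spaces that is a locally isometric covering over $X\setminus Z$ and preserves distances to points over $Z$. Then $X'$ is CAT(0).

**(C2)** ([BH, III.$\mathcal G$.2.15].) Suppose that the charts of a connected orbifold carry compatible locally CAT(0) length metrics, and that the underlying metric space is complete. Then the orbifold is developable. In particular, its local groups inject into its fundamental group.

**Lemma 4.4.** *The group $\Lambda$ is nontrivial.*

*Proof. Step 1: local models.* Fix $p\in D$. Let $D_{a_1},\dots,D_{a_k}$ be the mirrors through $p$. By Lemma 4.1, $k\le2$ and the $a_i$ are mutually orthogonal. Put $d_i=97$ if $D_{a_i}$ is in the orbit of $D_v$, and $d_i=101$ otherwise. The corresponding conjugates $\sigma_i$ of $\sigma_v,\sigma_w$ generate a subgroup $R\cong(\mathbb Z/2)^k$ of $\Gamma$.

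Choose a real vector $b$ with $b^2>0$ orthogonal to all the $a_i$. Since $b^\perp$ contains no positive plane, $(\omega,b)$ does not vanish on $D$. So
$$z_i=(\omega,a_i)/(\omega,b)$$
is a holomorphic equation of $D_{a_i}$. The element $\sigma_i$ negates $z_i$ and fixes $z_j$ for $j\ne i$. Put
$$\widetilde Y=\{(q,u)\in D\times\mathbb C^k:u_i^{d_i}=z_i(q)\text{ for all }i\}.$$
As the $d_i$ are odd, $R$ acts on $\widetilde Y$, with $\sigma_i$ negating $u_i$. Let $Y=\widetilde Y/R$ and $s_i=u_i^2$.

Then $Y$ is the complex manifold obtained from $D/R$ by adjoining the roots $s_i$ of $s_i^{d_i}=z_i^2$. In turn, $\widetilde Y$ is obtained from $Y$ by adjoining square roots of the $s_i$. Give $\widetilde Y$ the length metric pulled back from $D$, and give $Y$ the quotient metric.

A continuous complex function on an interval has continuous roots of every order. So paths lift through all these branched coverings, and their lengths are preserved.

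*Step 2: $\widetilde Y$ is CAT(0).* Adjoin the $u_i$ one at a time and apply (C1). Each branch locus is convex, being the fixed set of the isometry induced by $\sigma_i$. Distances to points over it are preserved, because such points have unique preimages and paths lift.

*Step 3: a winding bound.* We claim that along a geodesic segment of $D$ on which $z_i\ne0$, the argument of $z_i$ changes by less than $10\pi$.

The geodesic has the form $[\exp(tA)\omega]$, where $A$ is diagonalizable over $\mathbb R$ with eigenvalues among $0,\pm\lambda_1,\pm\lambda_2$. Thus the numerator and the denominator of $z_i$ are each complex linear combinations of at most five real exponentials.

Multiply such a function by a constant so that its real part is not identically zero. That real part has at most four zeros, by Rolle's theorem. So the argument of the function changes by less than $5\pi$. This proves the claim.

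*Step 4: $Y$ is CAT(0).* The space $Y$ is a proper length space, hence geodesic. The projection $\widetilde Y\to Y$ is 1-Lipschitz, so lifts of geodesics are geodesics. It suffices to lift every geodesic triangle in $Y$ to a closed triangle in $\widetilde Y$, since the comparison inequality then descends. For this, each $s_i$ must have a continuous square root along the boundary of the triangle.

If $s_i$ vanishes somewhere on the boundary, cut the boundary at that point and take a square root on the resulting interval.

Suppose that $s_i$ does not vanish there. Lift each side separately. If there is a second index $j$, the lifted side meets the convex set $\{u_j=0\}$ in an interval, possibly empty. Hence it projects to a union of at most three geodesic segments of $D$.

There are at most nine segments in all. By Step 3 and the equation $s_i^{d_i}=z_i^2$, the argument of $s_i$ changes around the triangle by less than
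$$\frac{2}{d_i}\cdot9\cdot10\pi<2\pi.$$
So its winding number is zero, and the square root exists.

*Step 5: the orbifold.* The finite stabilizer $\Gamma_p$ preserves each mirror through $p$, by Lemma 4.1, and therefore normalizes $R$. Let $B$ be a small ball about $p$, and let $Y_B$ be the part of $Y$ over $B/R$. The branched covering $Y_B\to B/R$ corresponds to the $\Gamma_p$-invariant subgroup
$$\textstyle\bigoplus_i d_i\mathbb Z\subset\mathbb Z^k=\pi_1\bigl((B\setminus\mathcal H)/R\bigr).$$
So the elements of $\Gamma_p/R$ lift to $Y_B$, and $B/\Gamma_p$ is the quotient of $Y_B$ by the finite group of all lifts.

These charts define an orbifold structure on $\mathcal F$. It is obtained from that of $\Gamma\backslash D$ by replacing the weight 2 along the two mirror divisors by 97 and 101. By (F1), its fundamental group is $\Lambda$.

In every chart, the length of a path equals the length of its image in the complete metric space $\Gamma\backslash D$. The chart metrics are therefore compatible, and they are locally CAT(0) by Step 4. By (C2), $\Lambda$ contains $\mathbb Z/97$. ∎

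### 4.4. An irreducible hypersurface

Let $V_5\subset\mathbb P^6$ be the quintic del Pezzo threefold. Its automorphism group is $\mathrm{PGL}_2$. Let
$$M\subset|\mathcal O_{V_5}(2)|=\mathbb P^{22}$$
be the set of smooth quadric sections. These are K3 surfaces of degree 10, so there is a period morphism $M\to\mathcal F$. Mukai [Mu, §4] proved that it induces a birational equivalence between $|\mathcal O_{V_5}(2)|/\mathrm{PGL}_2$ and $\mathcal F$.

**Lemma 4.5.** *There is a filling $\pi_1(M)\to\Lambda$.*

*Proof.* We first show that the periods of surfaces $S\in M$ avoid $\mathcal H$. Let $h$ be the hyperplane class. A marking identifies $H^2(S,\mathbb Z)$ with the overlattice of $\mathbb Zh\oplus L$ obtained by adjoining $(h+\ell)/10$.

A period on $D_{gw}$ gives an algebraic root orthogonal to $h$. By Riemann–Roch this contradicts the ampleness of $h$.

Suppose the period lies on $D_{gv}$. Since $gv\equiv\ell\pmod{5L}$, the class $(h+gv)/5$ is integral and algebraic. It has square 0 and degree 2, so it is effective. But an effective divisor of degree 2 on $S$ is a smooth conic, a pair of lines or a double line, and each of these has negative square. This is a contradiction.

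The period map therefore induces a homomorphism $\pi_1(M)\to\Pi\to\Lambda$.

Choose a dense Zariski open set $\mathcal F_0\subset\mathcal F$ such that $\Gamma$ acts freely on its preimage $D_0$. In particular $D_0\cap\mathcal H=\emptyset$. By the Torelli theorem, the polarized surfaces parametrized by $\mathcal F_0$ have no nontrivial automorphisms. By Mukai's theorem we may shrink $\mathcal F_0$ so that its preimage $M_0\subset M$ is a principal $\mathrm{PGL}_2$-bundle over it.

By (F1), the map $\pi_1(\mathcal F_0)\to\Pi$ is onto. Its kernel is normally generated by meridians of the divisors of $D\setminus\mathcal H$ that lie outside $D_0$. There are finitely many such divisors modulo $\Gamma$. Their meridians, as well as $m_v$ and $m_w$, are represented by holomorphic discs in $\mathcal F$ whose punctured parts lie in $\mathcal F_0$. Hence $\pi_1(\mathcal F_0)\to\Lambda$ is a filling.

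Every arc in $\mathcal F_0$ lifts to an arc in $M_0$. Indeed, every conic over the field of convergent Laurent series has a point, so every $\mathrm{PGL}_2$-torsor over that field is trivial. The kernel of the surjection $\pi_1(M_0)\to\pi_1(\mathcal F_0)$ is generated by the class of the arc $z\mapsto\operatorname{diag}(z,1)\cdot S$.

Thus $\pi_1(M_0)\to\Lambda$ is a filling. It factors through the surjection $\pi_1(M_0)\to\pi_1(M)$, and arcs in $M_0$ are arcs in $M$. ∎

*Proof of Theorem 2.* The set $\mathbb P^{22}\setminus M$ is a dual variety, hence irreducible. It is a hypersurface, since otherwise $M$ would be simply connected, contrary to Lemmas 4.4 and 4.5.

By Theorem 4 there are an irreducible plane curve $C$ and a surjection $\pi_C\to\Lambda$ with central kernel $A$. By Lemmas 4.3 and 4.4 the group $\Lambda$ is infinite, and hence so is $\pi_C$.

By Lemma 4.3, $A$ maps onto every finite quotient of $\pi_C$. Every such quotient is therefore abelian, and factors through $\pi_C^{\rm ab}=\mathbb Z/\deg C$. ∎

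## 5. Proof of Theorem 3

By the Lefschetz theorem for quasi-projective varieties [HL2] and resolution of singularities, we may write $G=\pi_1(X)$ with $X=S\setminus Z$. Here $S$ is a smooth projective surface and $Z$ is a reduced curve with components $Z_1,\dots,Z_r$. If $G$ is projective we take $r=0$.

Let $\mathcal L$ be a sufficiently high power of an ample line bundle on $S$. Let $\mathcal L'=\mathcal L^k$ with $k\gg0$, and put $d=\mathcal L\cdot\mathcal L'$. Let
$$U\subset H^0(\mathcal L)\oplus H^0(\mathcal L')$$
consist of the pairs $(s,t)$ whose zero scheme is a set of $d$ distinct points of $X$.

The complement of $U$ is $\Delta_0\cup\dots\cup\Delta_r$. Here $\Delta_0$ is the locus where some common zero is not transverse, and $\Delta_j$, for $j\ge1$, is the locus where some common zero lies on $Z_j$. Each is a closed cone, and is irreducible because it is the image of an irreducible incidence variety. They are hypersurfaces, with the following local equations.

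- Suppose the zero scheme is finite, lies in $X$, and is reduced except for one point of length two. Then $\Delta_0$ is smooth, with equation $(x(p_1)-x(p_2))^2$. Here $p_1,p_2$ are the two nearby zeros, and $x$ is a local function that is a coordinate on the length two scheme.
- Suppose there are $d$ distinct zeros, and exactly one lies on $Z$, at a smooth point of $Z$ belonging to $Z_j$. Then $\Delta_j$ is smooth, and its equation is that of $Z_j$ evaluated at this zero.

So $U$ is a cone complement with $r+1$ components. Let $\mu_j$ be a meridian of $\Delta_j$.

The diagonals in $X^d$ have complex codimension two. Hence the space of unordered configurations of $d$ points in $X$ has fundamental group $G^d\rtimes S_d$. Taking zeros gives a homomorphism
$$\rho:\pi_1(U)\longrightarrow G^d\rtimes S_d.$$
Call an element a *reflection on $\{i,j\}$* if its permutation is $(ij)$, its $i$-th and $j$-th coordinates are mutually inverse, and its other coordinates are trivial. Reflections have order two, and $\rho(\mu_0)$ is a reflection. Thus $\rho$ factors through
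$$Q=\pi_1(U)/\langle\!\langle\mu_0^2\rangle\!\rangle.$$

### 5.1. Fixing two zeros

Let $B$ be the variety of pairs $(\xi,s)$, where $\xi\subset X$ is a two-point set and $s\in H^0(\mathcal L)$ vanishes on $\xi$. It is a vector bundle over the two-point configuration space, so $\pi_1(B)=G^2\rtimes S_2$. Put
$$\widehat U=\{(\xi,s,t):(s,t)\in U,\ s|_\xi=t|_\xi=0\}.$$
This is a dense open subset of a vector bundle over $B$, so it is connected. It is also a finite covering of $U$. Therefore $\pi_1(U)$ acts transitively on pairs of zeros, and $\pi_1(\widehat U)$ is the stabilizer of the pair $\{1,2\}$.

Let $F_{\xi,s}$ be the fibre of the smooth morphism $\widehat U\to B$. By Bertini's theorem it is nonempty whenever $C_s=\{s=0\}$ is a reduced curve that is smooth at $\xi$ and contains no $Z_j$.

For sufficiently ample $\mathcal L$, these conditions fail only in codimension at least two. For reducedness, note that a nonreduced curve is singular at some point of any fixed ample curve avoiding $\xi$, and this has codimension $3-1=2$.

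By (F3), for general $(\xi,s)$ the sequence
$$\pi_1(F_{\xi,s})\longrightarrow\pi_1(\widehat U)\longrightarrow G^2\rtimes S_2\longrightarrow1\tag{3}$$
is exact. In particular,
$$\ker\rho\subset\operatorname{im}\pi_1(F_{\xi,s}).\tag{4}$$

Let $H=\operatorname{im}\rho$. By transitivity, $H$ contains a reflection on $\{1,2\}$. Conjugating it and using the surjectivity in (3), we obtain all reflections on $\{1,2\}$. By transitivity again, $H$ contains all reflections.

The reflections generate $K_d(G)\rtimes S_d$. Indeed, they lie in this group, and they generate $S_d$ and all elements $(\dots,g,\dots,g^{-1},\dots)$. The latter generate $K_d(G)$, because
$$(g,g^{-1})(h,h^{-1})\bigl((hg)^{-1},hg\bigr)=([g,h],1).$$
Hence
$$H\supset K_d(G)\rtimes S_d.\tag{5}$$
Equality holds if $r=0$, since $\pi_1(U)$ is then generated by conjugates of $\mu_0$.

### 5.2. Centrality

**Lemma 5.1.** *The kernel of $Q\to H$ is central.*

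*Proof.* The centralizer of this kernel is a normal subgroup, and the $\mu_j$ normally generate $Q$. So it suffices to show, for each $j$, that some meridian of $\Delta_j$ centralizes the kernel.

Fix a general $s$. The curve $C_s$ is smooth and connected, is transverse to $Z$, and meets every $Z_j$. As $k\gg0$, all sections of $\mathcal L'|_{C_s}$ extend to $S$, and $\mathcal L'|_{C_s}(-\xi)$ is very ample for every effective divisor $\xi$ of degree two on $C_s$.

For such a divisor $\xi$, let $W_\xi\subset H^0(S,\mathcal L')$ consist of the sections vanishing on $\xi$. Let $T_\xi\subset W_\xi$ consist of those $t$ for which $t|_{C_s}\ne0$ and the *residual divisor* $\operatorname{div}(t|_{C_s})-\xi$ is reduced and disjoint from $Z$. Let $T^\circ$ be the smooth variety of pairs $(\xi,t)$ with $\xi$ reduced and disjoint from $Z$, and $t\in T_\xi$.

The map $(\xi,t)\mapsto(s,t)$ sends $T^\circ$ into $U$, except along the divisor where the residual divisor meets $\xi$. At a general point of any component of this divisor, exactly one residual point meets one point of $\xi$. Both points are locally single-valued holomorphic functions on $T^\circ$. So the equation of $\Delta_0$ pulls back to a square, and the meridian maps to an even power of a conjugate of $\mu_0$. By (F1) we obtain a homomorphism
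$$\pi_1(T^\circ)\longrightarrow Q.$$
Since $F_{\xi,s}\subset T_\xi$, it follows from (4) that the image of $\pi_1(T_\xi)$ contains $\ker(Q\to H)$ for general $\xi$.

Now allow $\xi$ to be any effective divisor of degree two. Call a two-dimensional subspace $A\subset W_\xi$ *good* if:

- its residual divisors form a base point free pencil;
- the resulting map $C_s\to\mathbb P^1$ is simply branched; and
- the points of $C_s\cap Z$ map to distinct points that are not branch values.

This is a Zariski open condition on $(\xi,A)$. By very ampleness, a general $A$ is good for every $\xi$.

For good $A$, the set $A\cap T_\xi$ is the complement in $A$ of finitely many lines through the origin. They correspond to the branch values and the points of $C_s\cap Z$. Their number is constant by Riemann–Hurwitz, so these complements form a locally trivial fibration over the space of good pairs.

By (F2), the map $\pi_1(A\cap T_\xi)\to\pi_1(T_\xi)$ is onto for general $A$. The good subspaces of $W_\xi$ form a connected set, so it is onto for every good $A$.

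Choose a small holomorphic disc of divisors $\xi_z$ as follows.

- For $j=0$, take $\xi_z=\{x^2=z\}$, where $x$ is a local coordinate centred at a general point of $C_s$.
- For $j\ge1$, take $\xi_z=\{x=z\}+q$, where $x$ is centred at a point of $C_s\cap Z_j$ and $q$ is general.

For small $z\ne0$, the divisor $\xi_z$ is general in the sense required by (4).

Choose a holomorphic family of good subspaces $A_z\subset W_{\xi_z}$ over the whole disc. Choose a holomorphic section $t_z\in A_z\cap T_{\xi_z}$ whose residual divisor is disjoint from $\xi_z$. The fibration with fibres $A_z\cap T_{\xi_z}$ is trivial over the disc, and its part over the punctured disc lies in $T^\circ$.

Hence the loop $(\xi_z,t_z)$, $|z|=\epsilon$, commutes in $\pi_1(T^\circ)$ with the image of $\pi_1(A_\epsilon\cap T_{\xi_\epsilon})$. That image equals the image of $\pi_1(T_{\xi_\epsilon})$. So the image of the loop in $Q$ centralizes $\ker(Q\to H)$.

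Finally, the local equations above show that the disc $z\mapsto(s,t_z)$ meets $\Delta_j$ transversally at a smooth point, and meets no other $\Delta_i$. The loop is therefore a meridian of $\Delta_j$. ∎

### 5.3. End of the proof

By Proposition 2.1,
$$\overline Q=\pi_1(U)/[\pi_1(U),\mu_0^2]$$
is the group of a cone complement with $r+1$ components.

Let $n\in\ker(\overline Q\to H)$ and $g\in\overline Q$. By Lemma 5.1, $[n,g]$ is a power of $\mu_0^2$. Its linking number with $\Delta_0$ is zero, so $[n,g]=1$. Thus $\ker(\overline Q\to H)$ is central.

This kernel contains $\mu_0^2$ and $\delta$, and hence the new scalar loop. Projectivizing and applying (F2), we obtain a plane curve $C$ with $r+1$ components such that $\pi_C$ is a central extension of $H$. If $G$ is projective, then $C$ is irreducible and $H=K_d(G)\rtimes S_d$.

It remains to embed $G$. Write $G^{\rm ab}$ as the sum of $\mathbb Z^b$ and a finite group of exponent $m$. Let $n_1,\dots,n_b:G\to\mathbb Z$ be the coordinates, and let $g_1,\dots,g_b\in G$ lift the basis of $\mathbb Z^b$. We may assume $d>m+b$. The formula
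$$\iota(g)=\bigl(\underbrace{g,\dots,g}_{m},\ g_1^{-mn_1(g)},\dots,g_b^{-mn_b(g)},\ 1,\dots,1\bigr)$$
defines an injective homomorphism $G\to K_d(G)$, and $K_d(G)\subset H$ by (5).

For $g\ne1$, the element $\iota(g)$ does not commute with the transposition $(1\,d)\in H$. Since $\pi_C/Z(\pi_C)$ is a quotient of $H$ by a central subgroup, $G$ embeds in it. ∎

**Corollary 5.2.**

1. *Every finite group embeds in $\pi_C/Z(\pi_C)$ for some irreducible plane curve $C$ with $\pi_C$ finite.*
2. *The word problem is solvable in every plane curve group if and only if it is solvable in every quasi-projective group.*

*Proof.* (1) Finite groups are projective, by a theorem of Serre. For finite $G$, Theorem 3 gives a group $\pi_C$ whose centre has finite index. Its commutator subgroup is finite by Schur's theorem, and its abelianization is finite because $C$ is irreducible.

(2) Plane curve groups are quasi-projective. Conversely, an element of $\pi_C$ is central exactly when it commutes with a finite generating set. So solvability of the word problem passes from $\pi_C$ to $\pi_C/Z(\pi_C)$, and then to its finitely generated subgroups. ∎

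**Scope.** The construction of §2 introduces singularities worse than nodes and cusps. We make no claim about residual finiteness for curves with only nodes and cusps, or for line arrangements. We have not computed the degree of the curve in Theorem 2.
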